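\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\bv}{\mathbf v}
\newcommand{\bU}{\mathbf U}
\newcommand{\bL}{\mathbf L}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}

\title{\bf Crow's mechanism and\\ $3d$ long-wave instability of vortex pairs}
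\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
In 1970 Crow predicted, from a filament model, that two antiparallel vortices are unstable to long bending waves. We prove this instability for the three-dimensional Euler equations, with no smallness assumption on the cores. Every symmetric translating pair with compact, separated cores and Morse index one has, for each small axial wave number $k\ne0$, an eigenvalue $\lambda=\nu|k|+O(k^2\log|k|)$ with $\nu>0$. The class includes the pairs given by Norbury's variational principle. For smooth pairs, each such mode is the leading term of an exact solution which leaves the pair exponentially. The proof combines ($i$) a splitting of the fiber Leray projector which isolates its logarithmic singularity at $k=0$; ($ii$) a polar blow-up of $(\lambda,k)=(0,0)$, where infinitely many eigenvalues collide; and ($iii$) a dilation identity which turns the Morse index into the sign required for instability.

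{\footnotesize\tableofcontents}

\section{Introduction}

Two parallel vortex columns of opposite circulation, such as those trailing an aircraft, translate together at constant speed. Crow \cite{Cr} explained why they do not stay straight: a long sinusoidal bending, symmetric about the plane between the columns, is amplified by the strain that each exerts on the other. His calculation replaces the vortices by curves and cuts off the Biot--Savart integral. The cut-off was later determined by formal asymptotics \cite{MS}. The instability has been observed in experiments and computed for thick cores, see \cite{BBC} and the review \cite{LLW}.

Translating pairs were constructed as solutions of the planar Euler equations by Norbury \cite{No} and by many later authors, e.g.\ \cite{SV}. Several families are orbitally stable under planar mirror-symmetric perturbations \cite{BNL,AC}. Much less is known in three dimensions. The bending of a pair has been analysed in filament models \cite{KMD,BFM}. For the Euler equations there are spectral results on a single axisymmetric column \cite{GS,AO}, and geometric optics detects the growth of short wave packets \cite{FV,LH}. None of these results gives an eigenvalue of a pair at long wavelength. To our knowledge, Crow's instability has not been proved for any solution of the Euler equations.

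Let $\bU(x,y)$ be the velocity of a pair in the frame moving with it, and let $\bL$ be the Euler operator linearized at $\bU$. We look for solutions of $\partial_t\bv=\bL\bv$ of the form
\begin{equation}\label{mode}
e^{\lambda t+ikz}\,V(x,y),\qquad V\in H^1(\R^2;\C^3)\setminus\{0\}.
\end{equation}

\begin{itemize}
\item {\sc Questions:} {\it Is there a mode \eqref{mode} with $\re\lambda>0$ for every small $k\neq0$? Must the cores be thin? Does the nonlinear flow follow this mode?}
\end{itemize}

There are three obstacles.
\begin{itemize}
\item[i)] {\sc Infinite multiplicity.} At $k=0$ the vortex lines can be moved along each streamline independently. The eigenvalue $0$ is therefore defective and infinitely degenerate. It gives rise to infinitely many Kelvin waves with frequencies of order $k$, which is also the order of the expected growth rate.
\item[ii)] {\sc Logarithmic singularity.} The pressure is nonlocal, and the linearized operator is not twice differentiable at $k=0$.
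\item[iii)] {\sc No explicit profile.} The pairs are obtained variationally. Neither the shape of their streamlines nor their nondegeneracy comes with the construction.
\end{itemize}

Vortex pairs and their Morse index are introduced in Definition \ref{def:pair}.

\begin{theorem}\label{main}
For any vortex pair of Morse index one there exist $\nu,k_0>0$ such that, for any $0<|k|\le k_0$:

\noindent$\bullet$ the linearized Euler equations have a mirror-symmetric solution \eqref{mode} with
\[
\lambda=\nu|k|+O\big(k^2\,|\log|k||\big),\qquad \re\lambda>0;
\]
\noindent$\bullet$ if the vorticity function is $C^\infty$, this mode is the leading term, as $t\to-\infty$, of an exact solution of the Euler equations with period $2\pi/|k|$ in $z$. In particular the pair is nonlinearly unstable.
\end{theorem}

The theorem is the combination of Theorems \ref{thm:index}, \ref{thm:crow} and \ref{thm:nl}. Some remarks are in order.

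\smallskip
\noindent{\sc 1. The pairs covered.} Up to a constant factor, the vorticity function may be any increasing function with mild regularity and growth. The speed, flux constant and energy are arbitrary positive numbers (Proposition \ref{prop:exist}).

\smallskip
\noindent{\sc 2. A three-dimensional effect.} Section \ref{sec:index} shows that, for these pairs, Arnold's second variation is definite modulo translations on planar symmetric rearrangements with fixed impulse. The instability thus occurs for pairs which pass the planar stability test.

\smallskip
\noindent{\sc 3. The growth rate.} Theorem \ref{thm:crow} gives $\nu^2\ge-c'\tau$, where $c'$ is the derivative of the speed with respect to the impulse and $\tau$ is an explicit tension. For thin uniform cores of radius $r$, circulation $\Gamma$ and separation $d$, formally $-c'\tau\approx(\Gamma/2\pi d)^2(\log(d/r)+\frac34)$. This is the long-wave limit of Crow's formula, including the constant. The comparison is not used below.

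\smallskip
\noindent{\sc 4. What is not proved.} We do not locate the most unstable wave number. We do not treat vortex patches, nor cores which touch, as in the Lamb--Chaplygin dipole.

\smallskip
We now outline the argument. Part I, on the linear problem, adapts the method by which Berti, Maspero and Radakovic \cite{BMR} obtained the $3d$ Benjamin--Feir spectrum of Stokes waves. They write a nonlocal fiber operator as an analytic term plus a singular scalar times another analytic term. They then resolve the collision of eigenvalues at the origin in polar coordinates.

\noindent$\bullet$ {\sc Fiber Leray projector.} Here the singular scalar is $\log|k|$ (Proposition \ref{prop:leray}). At leading order it multiplies an operator of rank one, whose range is spanned by a translation. The nilpotent part of the planar operator annihilates this range. This removes obstacle ii).

\noindent$\bullet$ {\sc Polar blow-up.} The block-diagonalization of a $4\times4$ matrix in \cite{BMR} is not available, because of i). Instead we prove that the planar resolvent has a pole of order two and set $\lambda=|k|s$. The limit $k\to0$ is an eigenvalue problem for a compact self-adjoint operator. Kelvin waves correspond to its negative eigenvalues and instabilities to its positive ones.

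\noindent$\bullet$ {\sc Dilation.} Testing this operator on a uniform displacement and on a dilation gives the criterion $c'<c/P$, where $c$ is the speed and $P$ the impulse. Conditions on the sign of $c'$ are known at a formal level for the Gross--Pitaevskii equation \cite{KR}. A second use of the dilation shows that Morse index one implies the criterion. Two nodal arguments complete the treatment of iii).

Part II constructs the nonlinear solution by the high-order approximation method of Grenier \cite{Gr}.

\section{Main results}

We write $X=(x,y)$, $\HH=\{y>0\}$, $J(v_1,v_2)=(v_2,-v_1)$ and $\nabla^\perp=J\nabla$. The Dirichlet Green operator of $-\Delta$ in $\HH$ is denoted by $G$.

\begin{definition}\label{def:pair}{\bf (Vortex pair)}
Let $c,\mu>0$ and $0<\alpha<1$. Let $f\in C^{1,\alpha}_{\rm loc}(\R)\cap C^\infty(\mu,\infty)$ satisfy $f=0$ on $(-\infty,\mu]$ and $f'>0$ on $(\mu,\infty)$. A vortex pair is a nonzero function $\omega\in C_c(\HH)$, even in $x$ and nonincreasing in $|x|$, such that
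\[
\omega=f(\psi),\qquad \psi:=\varphi-cy,\qquad \varphi:=G\omega .
\]
Its core is $\Omega:=\{\psi>\mu\}\subset\HH$. Its Morse index is the largest dimension of a subspace of $\dot H^1_0(\HH)$ on which the form
\[
\mathfrak a(\phi):=\int_\HH|\nabla\phi|^2-f'(\psi)\phi^2
\]
is negative definite.
\end{definition}

We abbreviate $f'(\psi)$ to $f'$ and extend $\omega,\varphi,\psi$ as odd functions of $y$. Then $U:=\nabla^\perp\psi\in C^{2,\alpha}$, and $\bU:=(U,0)$ is a steady Euler flow. The circulation, impulse and energy are
\[
\Gamma:=\int_\HH\omega,\qquad P:=\int_\HH y\omega,\qquad E:=\frac12\int_\HH|\nabla\varphi|^2 .
\]
Multiply $-\Delta\varphi=\omega$ by $X\cdot\nabla\varphi$ and by $y\varphi_y$, and use $\int_\HH\omega X\cdot\nabla\psi=2\int_\HH\omega y\psi_y$. This gives the Pohozaev identities
\begin{equation}\label{poho}
\int_\HH\omega\,X\cdot\nabla\psi=-cP,\qquad \int_\HH\varphi_y^2=E+\tfrac12cP .
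\end{equation}

\begin{proposition}\label{prop:exist}{\bf (Existence)}
Let $f_0$ be as in Definition \ref{def:pair}, with $f_0'$ of polynomial growth. For any $c,E>0$ there are a constant $\ell>0$ and a vortex pair of Morse index one with $f=\ell f_0$, speed $c$ and energy $E$.
\end{proposition}

\begin{proposition}\label{prop:core}{\bf (Geometry of the core)}
For any vortex pair, $\psi$ has a unique critical point in $\HH$, and it is a nondegenerate maximum. The core is a topological disc filled by closed streamlines. Their period $T$ is positive and belongs to $C^2(\overline\Omega)$, and to $C^\infty(\overline\Omega)$ if $f\in C^\infty$.
\end{proposition}

These propositions are proved in Appendices \ref{app:exist} and \ref{app:core}.

\smallskip
\noindent{\bf Transport operators.} We write $L^2,H^1$ for spaces of complex functions or vector fields on $\Omega$, and $\langle\cdot,\cdot\rangle$ for the $L^2$ product. Set
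\[
D:=U\cdot\nabla,\qquad \cL\xi:=D\xi-\xi\cdot\nabla U .
\]
With its maximal domain, $D$ is skew-adjoint on $L^2$. The orthogonal projector $\Pi$ onto $\ker D$ is the time average along streamlines, cf.\ \cite{LiZ}. Since $\psi_x=-Dy$ and $\psi_y=Dx$, the functions $\psi_x,\psi_y,\omega_x,\omega_y$ have zero average.

\smallskip
\noindent{\bf Linearization.} A field is \emph{symmetric} if its second component is odd in $y$ and the others are even. Fields on $\Omega$ are extended symmetrically to the mirror image of $\Omega$, and by zero elsewhere. If $\PP$ is the Leray projector, a perturbation $\bv$ of $\bU$ evolves by
\begin{equation}\label{euler}
\partial_t\bv=\bL\bv+\PP(\bv\times\curl\bv),\qquad
\bL\bv:=\PP(\bU\times\curl\bv+\bv\times\omega e_3).
\end{equation}
Let $\cL'\bz:=D\bz+(\nabla\bU)^\top\bz$. This operator acts as $J\cL J^{-1}$ on the first two components and as $D$ on the third. Since $\bU\times\curl\bz=\nabla(\bU\cdot\bz)-\cL'\bz$, we have
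\begin{equation}\label{cartan}
\bL\PP\bz=\PP\big(-\cL'\bz+\PP\bz\times\omega e_3\big).
\end{equation}

\noindent{\bf Displacement of the vortex lines.} For a planar field $\zeta$, let $e^{ikz}\PP_k\zeta$ be the first two components of $\PP(e^{ikz}(\zeta,0))$. The \emph{fiber Leray projector} $\PP_k$ has symbol $I-\eta\eta^\top/(|\eta|^2+k^2)$. Following the isovortical description of perturbations \cite{AK}, define
\[
L_k\xi:=-\cL\xi+\PP_k(\omega J\xi)|_\Omega,\qquad L_k:H^1\to L^2 .
\]
By \eqref{cartan},
\begin{equation}\label{reduction}
L_k\xi=\lambda\xi\quad\Longrightarrow\quad \bL\bv=\lambda\bv\quad\text{for}\quad \bv:=\PP\big(e^{ikz}(\omega J\xi,0)\big).
\end{equation}
At $k=0$,
\[
L_0\xi=-\cL\xi+\nabla^\perp G\varpi_\xi,\qquad \varpi_\xi:=-\dv(\omega\xi).
\]

\subsection{The planar problem}

Linearizing the steady equation among rearrangements of $\omega$, with a variation $\gamma$ of the speed, leads to
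\begin{equation}\label{steady}
\varpi=f'\,(I-\Pi)(G\varpi-\gamma y),\qquad \varpi\in L^2,\quad\gamma\in\C .
\end{equation}
Any solution satisfies $\Pi\varpi=0$. Translations give the solution $(\omega_x,0)$.

\begin{definition}\label{def:nd}{\bf (Nondegeneracy)}
A pair is nondegenerate if every solution of \eqref{steady} with $\int y\varpi=0$ satisfies $\varpi\in\C\omega_x$, and hence $\gamma=0$.
\end{definition}

For a nondegenerate pair, \eqref{steady} has a solution $\varpi_P$ with $\int y\varpi_P=1$ (Lemma \ref{lem:matrix}). The corresponding $\gamma$ is unique and real, and we denote it by $c'$.

\begin{theorem}\label{thm:index}{\bf (Pairs of Morse index one)}
A vortex pair of Morse index one is nondegenerate and satisfies
\[
c'\le\frac{c^2}{8E-3cP}<\frac cP .
\]
\end{theorem}

\subsection{The long-wave spectrum}

Since $\int_\Omega\varphi_y=c|\Omega|$, the second identity in \eqref{poho} gives
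\begin{equation}\label{tau}
\tau:=\int_\HH(\varphi_y-c\mathbf 1_\Omega)^2=E+\tfrac12cP-c^2|\Omega| .
\end{equation}
This number is positive because $\varphi_y>0$ on $\partial\HH$.

\begin{theorem}\label{thm:crow}{\bf (Instability criterion)}
Consider a nondegenerate pair, of any Morse index, with $c'<c/P$. There exist $k_0,C>0$ and $\nu>0$, with
\begin{equation}\label{nubound}
\nu^2\ \ge\ \max\Big\{-c'\tau,\ \ \frac{P\,(c-c'P)\,\tau}{4\big[(P-c|\Omega|)^2+|\Omega|\tau\big]}\Big\},
\end{equation}
such that for any $0<|k|\le k_0$ there is a symmetric mode \eqref{mode}, of the form \eqref{reduction}, with $\re\lambda>0$ and
\[
\big|\lambda-\nu|k|\big|\le Ck^2|\log|k|| .
\]
\end{theorem}

\subsection{Nonlinear instability}

\begin{theorem}\label{thm:nl}{\bf (Solutions leaving the pair)}
Let $f\in C^\infty$, and let $e^{\lambda t+ikz}V$ be a mode given by Theorem \ref{thm:crow}. Put $\sigma=\re\lambda$ and $\mathbb T=\R/\frac{2\pi}{|k|}\mathbb Z$. For any integer $m\ge3$ there are $t_*\in\R$ and a solution $\bv\in C((-\infty,t_*];H^m(\R^2\times\mathbb T))$ of \eqref{euler} such that
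\[
\|\bv(t)-\re(e^{\lambda t+ikz}V)\|_{H^m}\le Ce^{3\sigma t/2},\qquad t\le t_* .
\]
Consequently there is $\theta>0$ with the following property. For any small $\delta>0$, some initial datum $\delta$-close to $\bU$ in $H^m$ reaches $L^2$ distance $\theta$ from all $z$-independent flows within a time $O(|\log\delta|)$.
\end{theorem}

\subsection{Regularity of the fiber Leray projector}

\begin{proposition}\label{prop:leray}
On $\Omega$ we have $\PP_k=\PP_0+k^2\cS_k$, where
\[
\cS_k=\cS^{\rm I}(k^2)+\log|k|\;\cS^{\rm II}(k^2),
\]
and $\cS^{\rm I},\cS^{\rm II}$ are entire functions with values in the compact operators $L^2\to H^1$. Moreover:

\noindent$\bullet$ $\cS^{\rm II}(0)\zeta=-\frac1{2\pi}\big(\int_\Omega\zeta_1\big)e_1$;

\noindent$\bullet$ $\cS:=\cS^{\rm I}(0)$ is self-adjoint on $L^2$. If $\int_\Omega\zeta_1=0$, then $\langle\cS\zeta,\zeta\rangle=\|\chi\|_{L^2(\HH)}^2$, where $\chi\in L^2(\R^2)$ solves $\Delta\chi=\dv\zeta$.
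\end{proposition}

The proof is given in Appendix \ref{app:leray}.

\part{Linear instability}

\section{The planar resolvent}

Let $\mathcal O:=\{\re\lambda>0\}\cup\{|\lambda|<2\pi/\max T\}$.

\begin{lemma}\label{lem:transport}{\bf (Transport)}
The inverses $(\lambda+D)^{-1}$ on $L^2$ and $(\lambda+\cL)^{-1}$ on $H^1$ exist and are holomorphic in $\mathcal O\setminus\{0\}$. They have poles at $0$, and their norms are $O(1/\lambda)$ as $\lambda\to+\infty$. The function $(\lambda+D)^{-1}-\Pi/\lambda$ is holomorphic at $0$.

If $f\in C^\infty$, the same holds on every $H^m(\Omega)$, and both inverses preserve smooth fields which vanish to infinite order on $\partial\Omega$.
\end{lemma}

\begin{proof}
The field $Y:=TU$ is $C^2$ and divergence free, and its flow $\Psi_t$ has period $1$. We have
\[
\cL=T^{-1}[Y,\cdot\,]+\mathsf n,\qquad \mathsf n\xi:=(\xi\cdot\nabla\log T)\,U .
\]
Here $\mathsf n^2=0$, and $\mathsf n$ commutes with the push-forward $(\Psi_t)_*$ and with functions of $T$. By periodicity, the inverse of $\lambda+T^{-1}[Y,\cdot\,]$ is
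\[
A(\lambda):=\frac{T}{1-e^{-\lambda T}}\int_0^1e^{-\lambda Tt}\,(\Psi_t)_*\,dt .
\]
Hence $(\lambda+\cL)^{-1}=A-\mathsf nA^2$. On scalars, $(\lambda+D)^{-1}$ is given by the same formula as $A$. All the claims follow from these expressions.
\end{proof}

The identities $\dv\cL\xi=D\dv\xi$ and $\omega\cL\xi=\cL(\omega\xi)$ give, in the sense of distributions,
\begin{equation}\label{intertwine}
\varpi_{L_0\xi}=-D(\varpi_\xi-f'G\varpi_\xi),\qquad \dv L_0\xi=-D\dv\xi .
\end{equation}
If $\xi=L_0\eta$ with $\xi,\eta\in H^1$, it follows that
\begin{equation}\label{conserved}
\Pi\varpi_\xi=0,\qquad \Pi\dv\xi=0,\qquad \int y\varpi_\xi=-\int\psi_x\varpi_\eta+\int\omega_xG\varpi_\eta=0 .
\end{equation}
The last equality uses $G\omega_x=\psi_x$.

Translations and rotations along the streamlines span the space
\[
\cV_0:=\{\gamma e_1+aU\in H^1:\ \gamma\in\C,\ Da=0\}.
\]
We have $\cV_0\subset\ker L_0$. Indeed $\cL(aU)=0$ and $\varpi_{aU}=0$, while $L_0e_1=U_x-\nabla^\perp\psi_x=0$. Also $\varpi_{\gamma e_1+aU}=\gamma f'Dy$, so \eqref{intertwine} yields
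\begin{equation}\label{chain}
L_0\xi=\gamma e_1+aU\in\cV_0,\quad \Pi\varpi_\xi=0\quad\Longrightarrow\quad(\varpi_\xi,\gamma)\ \text{solves \eqref{steady}}.
\end{equation}
In this section and the next, the pair is assumed nondegenerate.

\begin{lemma}\label{lem:chain}
If $\xi\in H^1\cap L_0(H^1)$ and $L_0\xi\in\cV_0$, then $\xi\in\cV_0$.
\end{lemma}

\begin{proof}
By \eqref{conserved}, \eqref{chain} and nondegeneracy, $\varpi_\xi=-\gamma_1\omega_x$ for some $\gamma_1\in\C$. By \eqref{intertwine} we have $D\dv\xi=0$, so \eqref{conserved} gives $\dv\xi=0$.

Thus $\tilde\xi:=\xi-\gamma_1e_1$ is divergence free and $\tilde\xi\cdot\nabla\omega=0$. Since $f'>0$ in $\Omega$, we get $\tilde\xi=aU$, with $Da=\dv\tilde\xi=0$.
\end{proof}

\begin{proposition}\label{prop:res}{\bf (Pole of order two)}
For small $\lambda\ne0$ and $g\in H^1$, the equation $(\lambda-L_0)\xi=g$ has a unique solution $\xi=R(\lambda)g\in H^1$. As a bounded operator on $H^1$,
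\[
R(\lambda)=\lambda^{-2}\cN+\lambda^{-1}R_{-1}+R_0+\dots
\]
Moreover
\begin{equation}\label{laurent}
\cN(H^1)\subset\cV_0,\qquad \cN e_1=0,\qquad \cN=L_0R_{-1},\qquad R_{-1}=I+L_0R_0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{intertwine}, a solution satisfies, with $\varpi=\varpi_\xi$,
\begin{equation}\label{system}
\big(I-(\lambda+D)^{-1}f'DG\big)\varpi=(\lambda+D)^{-1}\varpi_g,\qquad \xi=(\lambda+\cL)^{-1}(\nabla^\perp G\varpi+g).
\end{equation}
Conversely, \eqref{system} implies $(\lambda+D)(\varpi_\xi-\varpi)=0$. Hence $\varpi=\varpi_\xi$ and $\xi$ is a solution.

The operator $(\lambda+D)^{-1}f'DG$ is compact on $L^2$ and small for large real $\lambda$. It is holomorphic in all of $\mathcal O$, because $\Pi f'D=0$. By the analytic Fredholm theorem and Lemma \ref{lem:transport}, $R(\lambda)=\sum_{j\ge-n}\lambda^jR_j$ near $0$, for some $n\ge2$.

The coefficients satisfy $R_{j-1}-L_0R_j=\delta_{j0}I$. Therefore $L_0R_{-n}=0$ and $R_{-n}=L_0R_{-n+1}$, and Lemma \ref{lem:chain} gives $R_{-n}(H^1)\subset\cV_0$. If $n\ge3$, then also $R_{-n+1}=L_0R_{-n+2}$. The same lemma then gives $R_{-n+1}(H^1)\subset\cV_0$, whence $R_{-n}=0$. So we may take $n=2$.

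Finally $R(\lambda)e_1=e_1/\lambda$, which shows that $\cN e_1=0$.
\end{proof}

\section{The long-wave operator}

Define $\cZ:=\omega J\cN$ and the closed subspace
\[
\cV:=\{-\gamma\omega e_2+\nabla b:\ \gamma\in\C,\ b\in H^1_0(\Omega),\ Db=0\}\subset L^2 .
\]
It contains $\omega J\cV_0$, because $Je_1=-e_2$ and $JU=-\nabla\psi$.

\begin{lemma}\label{lem:Z}
The operator $\cZ$ extends to a bounded self-adjoint operator on $L^2$ with range in $\cV$.
\end{lemma}

\begin{proof}
The bilinear form $\cW(\xi,\eta):=\int_\Omega\omega J\xi\cdot\eta$ is skew. The form $\cW(\eta,L_0\xi)$ is symmetric, since $\PP_0$ is symmetric and the transpose of $\cL$ is $-J\cL J^{-1}$. Therefore $\cW(L_0\xi,\eta)=-\cW(\xi,L_0\eta)$. Writing $g'=(-\lambda-L_0)R(-\lambda)g'$, we obtain
\[
\cW(R(\lambda)g,g')=-\cW(g,R(-\lambda)g')=\cW(R(-\lambda)g',g).
\]
Comparing the coefficients of $\lambda^{-2}$, we find that the real operator $\cZ$ is symmetric.

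It is also bounded on $H^1$. As in \cite{La}, for $g\in H^1$ with $\|g\|_{L^2}=1$, repeated use of the Cauchy--Schwarz inequality gives
\[
\|\cZ g\|_{L^2}\le\|\cZ^{2^j}g\|_{L^2}^{2^{-j}}\le\|\cZ\|_{H^1\to H^1}\|g\|_{H^1}^{2^{-j}} .
\]
Letting $j\to\infty$ proves the boundedness on $L^2$. The claim on the range follows from \eqref{laurent}.
\end{proof}

\begin{lemma}\label{lem:matrix}{\bf (Two test displacements)}
Equation \eqref{steady} has a solution with $\int y\varpi=1$, and
\begin{equation}\label{matrix}
\langle\cZ e_2,e_2\rangle=-c'\Gamma^2,\qquad \langle\cZ X,e_2\rangle=c\Gamma,\qquad \langle\cZ X,X\rangle=-cP .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi:=R_{-1}e_2=e_2+L_0R_0e_2$. Since $\varpi_{e_2}=-\omega_y$, \eqref{conserved} gives $\Pi\varpi_\xi=0$ and $\int y\varpi_\xi=\Gamma$. Moreover $L_0\xi=\cN e_2=\gamma e_1+aU\in\cV_0$. By \eqref{chain}, $\varpi_\xi/\Gamma$ is the required solution, and $\gamma=c'\Gamma$. Thus $\cZ e_2=-c'\Gamma\omega e_2+\nabla b$ with $b\in H^1_0(\Omega)$. This proves the first formula.

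For the dilation we have $G\varpi_X=-X\cdot\nabla\varphi$ and $\cL X=U-X\cdot\nabla U$. Since $\nabla^\perp\varphi=U+ce_1$,
\[
L_0X=-2U-ce_1\in\cV_0 .
\]
It follows that $R(\lambda)X=\lambda^{-1}X+\lambda^{-2}L_0X$, so $\cZ X=\omega(2\nabla\psi+ce_2)$. The other two formulas follow from $\int\omega\psi_y=0$ and \eqref{poho}.
\end{proof}

Let $\zeta=-\gamma\omega e_2+\nabla b\in\cV$. Then $\int_\Omega\zeta_1=0$, and the potential in Proposition \ref{prop:leray} is $\chi=\gamma\varphi_y+b$. Put $b_1:=(b+\gamma c)\mathbf 1_\Omega$. Since $\Pi\varphi_y=c$, the two terms in $\chi=\gamma(\varphi_y-c\mathbf 1_\Omega)+b_1$ are orthogonal. Hence, by \eqref{tau},
\begin{equation}\label{Bform}
\langle\cS\zeta,\zeta\rangle=|\gamma|^2\tau+\|b_1\|_{L^2}^2 .
\end{equation}
The compression $\cB$ of $\cS$ to $\cV$ is therefore compact and nonnegative. The \emph{long-wave operator}
\[
\mathcal M:=\cB^{1/2}\cZ\,\cB^{1/2}
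\]
is compact and self-adjoint on $\cV$. We set $\nu^2:=\max\sigma(\mathcal M)\ge0$, with $\nu\geq 0$.

\begin{lemma}\label{lem:nu}
The bound \eqref{nubound} holds. In particular $\nu>0$ if $c'<c/P$.
\end{lemma}

\begin{proof}
Suppose that $g\in L^2$ satisfies $|\langle\zeta,g\rangle|^2\le K\langle\cB\zeta,\zeta\rangle$ for all $\zeta\in\cV$. By the Riesz theorem, the projection of $g$ onto $\cV$ equals $\cB^{1/2}h$ with $\|h\|^2\le K$. By Lemma \ref{lem:Z},
\[
\langle\cZ g,g\rangle=\langle\mathcal Mh,h\rangle\le\nu^2K .
\]

First take $g=e_2/\Gamma$. Then $\langle\zeta,g\rangle=-\gamma$, so \eqref{Bform} allows $K=1/\tau$. By \eqref{matrix}, $\langle\cZ g,g\rangle=-c'$. This gives the first bound.

Next take $g=e_2/\Gamma+X/P$. Then $\langle\cZ g,g\rangle=c/P-c'$ and
\[
\langle\zeta,g\rangle=-2\gamma-\frac2P\int_\Omega b=-\frac2P\Big(\gamma\,(P-c|\Omega|)+\int_\Omega b_1\Big).
\]
By \eqref{Bform} we may choose $K=4P^{-2}\big((P-c|\Omega|)^2/\tau+|\Omega|\big)$. This gives the second bound.
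\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crow}]
Since $L_k$ depends only on $k^2$, let $k>0$. Put $\lambda=ks$ with $|s-\nu|\le\nu/2$. For small $k$, the operator
\[
\mathcal K_k(s):=k^2\,\omega J\,R(ks)\,\cS_k
\]
is compact on $L^2$ and holomorphic in $s$.

Suppose that $\zeta=\mathcal K_k(s)\zeta\ne0$, and let $\xi:=k^2R(\lambda)\cS_k\zeta\in H^1$. Then $\zeta=\omega J\xi$ and $(\lambda-L_0)\xi=k^2\cS_k\zeta$, that is, $L_k\xi=\lambda\xi$. The mode given by \eqref{reduction} has an $H^1$ profile. It is nonzero because $\PP_k\zeta=(\lambda+\cL)\xi\neq0$ on $\Omega$. It remains to find $s$ for which $I-\mathcal K_k(s)$ is not invertible.

By Propositions \ref{prop:res} and \ref{prop:leray},
\[
k^2R(ks)=s^{-2}\cN+O(k),\qquad \cS_k=\cS+\log k\;\cS^{\rm II}(0)+O(k^2\log k).
\]
The range of $\cS^{\rm II}(0)$ is $\C e_1$, so $\cN\cS^{\rm II}(0)=0$. The singular term therefore drops out at leading order:
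\begin{equation}\label{limit}
\|\mathcal K_k(s)-s^{-2}\cZ\cS\|\le\delta_k:=C_1k|\log k| .
\end{equation}

Since $\cZ$ has range in $\cV$ and vanishes on $\cV^\perp$, the operator $\cZ\cS$ is triangular on $\cV\oplus\cV^\perp$, with diagonal blocks $\cZ\cB$ and $0$. The nonzero eigenvalues of $\cZ\cB$ are those of $\mathcal M$, and
\[
(I-s^{-2}\cZ\cB)^{-1}=I+\cZ\cB^{1/2}(s^2-\mathcal M)^{-1}\cB^{1/2}.
\]
Thus $I-\nu^{-2}\cZ\cS$ is not invertible, while $\|(I-s^{-2}\cZ\cS)^{-1}\|\le C_2/|s-\nu|$ for $s\neq\nu$ near $\nu$.

Let $r:=4C_2\delta_k$. By \eqref{limit}, $\|(I-\mathcal K_k(s))^{-1}\|\le2C_2/r$ on the circle $|s-\nu|=r$. If $I-\mathcal K_k(s)$ were invertible in the whole disc, the maximum principle would give the same bound at $s=\nu$. As $2C_2\delta_k/r=\frac12$, \eqref{limit} would then make $I-\nu^{-2}\cZ\cS$ invertible. This contradiction provides $s$ with $|s-\nu|<r$ and completes the proof.
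\end{proof}

\section{Pairs of Morse index one}\label{sec:index}

In this section all functions are real. Consider Arnold's form
\[
\cQ(\varpi):=\int_\Omega\varpi\,G\varpi-\frac{\varpi^2}{f'},\qquad \varpi\in f'L^2,
\]
and denote by $\cQ(\cdot,\cdot)$ its polarization. From $f'(G\varpi)^2\ge2\varpi G\varpi-\varpi^2/f'$ we get
\begin{equation}\label{aQ}
\mathfrak a(G\varpi)\le-\cQ(\varpi).
\end{equation}

Let $\varpi_*:=X\cdot\nabla\omega$. Then $G\varpi_*=X\cdot\nabla\varphi-2\varphi$, and so
\begin{equation}\label{star}
\cQ(\varpi_*,\varpi)=-\int_\Omega(cy+2\psi)\varpi .
\end{equation}
An integration by parts and \eqref{poho} give $\int y\varpi_*=-3P$ and $\int\psi\varpi_*=cP-2\int\psi\omega$. Since $\psi>\mu>0$ in $\Omega$,
\begin{equation}\label{positive}
\cQ(\varpi_*)=cP+4\int_\Omega\psi\omega=8E-3cP>cP>0 .
\end{equation}
By \eqref{aQ}, every pair has Morse index at least one. From now on we assume that the index equals one. Then $\cQ$ is not positive definite on any plane.

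\begin{lemma}\label{lem:nodal}
If $\varpi=f'G\varpi$ and $\int\varpi=\int y\varpi=0$, then $\varpi\in\R\omega_x$.
\end{lemma}

\begin{proof}
The argument is of Courant type, as in \cite{LiC}. The function $\omega_x$ satisfies the hypotheses, and $\int xy\,\omega_x=-P\neq0$. Subtracting a multiple of it, we may assume $\int xy\,\varpi=0$. Suppose that $\phi:=G\varpi\not\equiv0$. It solves $\Delta\phi+f'\phi=0$ in $\HH$.

In polar coordinates near infinity, $\phi=\sum_{j\ge1}a_j\rho^{-j}\sin j\vartheta$, where $a_j$ is proportional to $\int\operatorname{Im}(x+iy)^j\,\varpi$. Hence $a_1=a_2=0$. By unique continuation there is a first nonzero coefficient $a_n$. We have $n\ge3$, and we may assume $a_n>0$.

Far out on the three rays $\vartheta=\frac{\pi}{2n},\frac{3\pi}{2n},\frac{5\pi}{2n}$, the function $\phi$ has signs $+,-,+$. On the boundary, $\phi_y(x,0)>0$ for large $x>0$, whereas $\int_\R\phi_y(x,0)\,dx=\int\varpi=0$. So $\phi<0$ just above some boundary point.

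If the first and third rays lie in the same nodal domain, a curve joining them in that domain separates the second ray from $\partial\HH$. In either case $\phi$ has at least three nodal domains $\Omega_1,\Omega_2,\Omega_3$.

The form $\mathfrak a$ vanishes on the span of $\phi\mathbf 1_{\Omega_1}$ and $\phi\mathbf 1_{\Omega_2}$. This span contains some $\tilde\phi\ne0$ which is $\mathfrak a$-orthogonal to $G\varpi_*$. Since $\mathfrak a(G\varpi_*)<0$ and the index is one, $\mathfrak a$ is nonnegative on the orthogonal complement of $G\varpi_*$. By the Cauchy--Schwarz inequality, $\tilde\phi$ lies in the kernel of $\mathfrak a$. It therefore solves $\Delta\tilde\phi+f'\tilde\phi=0$ and vanishes on $\Omega_3$. This contradicts unique continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
By \eqref{positive}, $\cQ\le0$ on the $\cQ$-orthogonal complement of $\varpi_*$. By \eqref{star}, this complement contains every $\varpi\in f'L^2$ with $\Pi\varpi=0$ and $\int y\varpi=0$. If such a $\varpi$ has $\cQ(\varpi)=0$, the Cauchy--Schwarz inequality places it in the kernel of $\cQ$. This means $\varpi=f'G\varpi$, so $\varpi\in\R\omega_x$ by Lemma \ref{lem:nodal}.

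A real solution of \eqref{steady} satisfies $\cQ(\varpi)=\gamma\int y\varpi$. The previous paragraph thus proves nondegeneracy.

The same identity gives $\cQ(\varpi_P)=c'$, while \eqref{star} gives $\cQ(\varpi_*,\varpi_P)=-c$. The Gram matrix
\[
\begin{pmatrix}8E-3cP&-c\\-c&c'\end{pmatrix}
\]
is not positive definite. Its first entry is positive, so $c'(8E-3cP)\le c^2$. We conclude by \eqref{positive}.
\end{proof}

\part{Nonlinear instability}

\section{Solutions leaving the pair}

Assume $f\in C^\infty$. For $\kappa\in k\mathbb Z$, let $\mathcal H^m_\kappa$ be the space of symmetric divergence-free fields in $e^{i\kappa z}H^m(\R^2;\C^3)$. Let $\mathcal D_\kappa$ be the space of fields $\PP\mathbf F$, where $e^{-i\kappa z}\mathbf F$ is smooth, independent of $z$, symmetric, and supported in the two closed cores. Since $\curl\PP\mathbf F=\curl\mathbf F$, the sum $\mathcal D$ of the spaces $\mathcal D_\kappa$ is stable under $(\bv,\bv')\mapsto\PP(\bv\times\curl\bv')$.

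\begin{lemma}\label{lem:solve}
The field $e^{ikz}V$ belongs to $\mathcal D_k$. For any $\mathbf h\in\mathcal D$, any integer $j\ge0$ and any $\lambda_1$ with $\re\lambda_1>0$, the equation
\[
(\partial_t-\bL)\bv=t^je^{\lambda_1t}\mathbf h
\]
has a solution $e^{\lambda_1t}\mathbf p(t)$, where $\mathbf p$ is a polynomial with coefficients in $\mathcal D$.
\end{lemma}

\begin{proof}
For $\re\beta>0$ and $\bv=e^{i\kappa z}(v,w)\in\mathcal H^m_\kappa$, $m\ge1$, set
\[
\xi:=(\beta+\cL)^{-1}v|_\Omega,\qquad \mathcal T(\beta)\bv:=\PP\big(e^{i\kappa z}(\omega J\xi,0)\big).
\]
The curl of $\mathcal T\bv$ is $e^{i\kappa z}(i\kappa\omega\xi,\,-\xi\cdot\nabla\omega-\omega\dv\xi)$, and $\dv\xi=-i\kappa(\beta+D)^{-1}w$. By Lemma \ref{lem:transport}, this curl is bounded in $H^m$. Hence $\mathcal T$ maps $\mathcal H^m_\kappa$ into $\mathcal H^{m+1}_\kappa$. The eigenfunction satisfies $\bv=\mathcal T(\lambda)\bv$, so it belongs to $\mathcal D_k$.

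Both $\omega J\xi$ and the curl have a fixed compact support. By Rellich's theorem, $\mathcal T(\beta)$ is compact on $\mathcal H^1_\kappa$. It is holomorphic in $\beta$ and small for large real $\beta$. Given $\mathbf h=\PP\mathbf F\in\mathcal D_\kappa$, the equation
\[
\bv=\mathcal T(\beta)\bv+\PP(\beta+\cL')^{-1}\mathbf F
\]
therefore has a solution $\bv(\beta)$ which is meromorphic in $\re\beta>0$. By iteration it is meromorphic in every $\mathcal H^m_\kappa$, with Laurent coefficients in $\mathcal D_\kappa$.

By \eqref{cartan}, $(\beta-\bL)\bv(\beta)=\mathbf h$. The residue at $\beta=\lambda_1$ of $j!\,e^{\beta t}(\beta-\lambda_1)^{-j-1}\bv(\beta)$ is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nl}]
Let $\bv_1:=\re(e^{\lambda t+ikz}V)$. By Lemma \ref{lem:solve} we can find successively real solutions of
\[
(\partial_t-\bL)\bv_n=\sum_{j+l=n}\PP(\bv_j\times\curl\bv_l),\qquad n\ge2 .
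\]
Each $\bv_n$ is a finite sum of terms $t^je^{\beta t}\mathbf h$ with $\re\beta=n\sigma$ and $\mathbf h\in\mathcal D$. Hence $\bv^a:=\sum_{n\le M}\bv_n$ solves \eqref{euler} up to an error bounded in $H^m$ by $C_Me^{M\sigma t}$, for $t\le0$.

Let $\bv^a+\mathbf r$ be the local solution of \eqref{euler} with $\mathbf r(t_0)=0$. The $H^m$ energy estimate for the Euler equations \cite[Ch.~3]{MB} gives
\[
\frac{d}{dt}\|\mathbf r\|_{H^m}\le C_0\big(1+\|\bv^a\|_{H^{m+1}}+\|\mathbf r\|_{H^m}\big)\|\mathbf r\|_{H^m}+C_Me^{M\sigma t},
\]
with $C_0$ independent of $M$.

Fix $M\ge2$ with $M\sigma\ge3C_0+1$. Then choose $t_*\le0$ such that $\|\bv^a\|_{H^{m+1}}\le1$ and $C_Me^{M\sigma t}<1$ for $t\le t_*$. By Gronwall's inequality and continuation, for any $t_0<t_*$ the solution exists on $[t_0,t_*]$ and
\[
\|\mathbf r(t)\|_{H^m}\le C_Me^{M\sigma t}.
\]
Let $t_0\to-\infty$. By local compactness, a subsequence converges to a solution on $(-\infty,t_*]$ with the same bound. By uniqueness it is the strong $H^m$ solution. Since $\|\bv^a-\bv_1\|_{H^m}\le Ce^{3\sigma t/2}$, the first assertion follows.

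The field $\bv_1$ has zero mean in $z$, and $\|\bv_1(t)\|_{L^2}$ is a positive multiple of $e^{\sigma t}$. So the $z$-dependent part of $\bv(t_1)$ has norm $\theta>0$ at some fixed, sufficiently negative time $t_1$. Starting from $\bv(t)$ with $t=\sigma^{-1}\log\delta-C$ proves the second assertion.
\end{proof}

\appendix

\section{Geometry of the core}\label{app:core}

We prove Proposition \ref{prop:core}. The use of nodal sets of derivatives of $\psi$ goes back to arguments such as \cite{CC}.

In the quadrant $\HH_+:=\{x>0,\,y>0\}$, the function $q:=-\psi_x$ satisfies $-\Delta q=-\omega_x\ge0$. It is nonzero and vanishes on the boundary and at infinity. By the strong maximum principle and Hopf's lemma,
\[
q>0\ \text{ in }\HH_+,\qquad \psi_{xx}(0,y)<0\ \text{ for }y>0,\qquad \psi_{xy}(x,0)<0\ \text{ for }x>0 .
\]
In particular all the critical points of $\psi$ in $\HH$ lie on the axis $x=0$.

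Since $\Delta q+f'q=0$, we have $\mathfrak a(h)\ge\int q^2|\nabla(h/q)|^2$ for $h\in H^1_0(\HH_+)$. We deduce:

\smallskip
$(*)$ \emph{A solution of $\Delta\Theta+f'\Theta=0$ has no bounded nodal domain $\Sigma\subset\HH_+$ with $\Theta=0$ on $\partial\Sigma$.}

\smallskip
\noindent Indeed, otherwise $h=\Theta\mathbf 1_\Sigma$ would satisfy $\mathfrak a(h)=0$, and would be a nonzero multiple of $q$ with bounded support.

Let $(0,y_0)$ be a critical point, and consider the rotational derivative
\[
\Theta:=x\psi_y-(y-y_0)\psi_x .
\]
It is odd in $x$ and solves $\Delta\Theta+f'\Theta=0$. On $y=0$ it equals $x\psi_y(x,0)$. At infinity $\Theta=x(-c+O(|X|^{-2}))$, so $\Theta<0$ in $\HH_+$ outside a ball.

By the theorem of Hartman and Wintner \cite{HW}, near $(0,y_0)$ the function $\Theta$ equals, up to higher order terms, a nonzero homogeneous harmonic polynomial in $(x,y-y_0)$. This polynomial is odd in $x$ and has degree $n\ge2$, so it has $n$ sectors of alternating sign in $x>0$. The quadratic part of $\Theta$ is $(\psi_{yy}-\psi_{xx})\,x(y-y_0)$.

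Suppose that $\psi_{yy}\ge\psi_{xx}$ at $(0,y_0)$. Then, whether $n=2$ or $n\ge3$, some positive sector lies above a negative one. The nodal domain which contains the beginning of the bisector of the positive sector is bounded. By $(*)$ it reaches a boundary point $(x_1,0)$ with $\psi_y(x_1,0)>0$.

Join $(0,y_0)$ to $(x_1,0)$ by a simple arc in this domain. Together with the two axes, the arc encloses a bounded region which contains a negative nodal domain. Since $\psi_y(\cdot,0)$ is decreasing, $\Theta\ge0$ on $[0,x_1]\times\{0\}$. So $\Theta$ vanishes on the whole boundary of that negative domain, contradicting $(*)$.

Hence $\psi_{yy}<\psi_{xx}<0$ and $\psi_{xy}=0$ at every critical point. The function $\psi(0,\cdot)$ has only strict maxima as critical points, so it has exactly one. The core is thus a disc foliated by regular closed level curves around this point.

Away from the centre, the regularity of $T$ follows from the implicit function theorem. Near the centre $\psi$ is smooth. The area-preserving Morse lemma \cite{CV} gives smooth area-preserving coordinates $\tilde X$ in which $\psi=h(|\tilde X|^2)$, with $h$ smooth and $h'(0)\ne0$. There $T=\pi/|h'(|\tilde X|^2)|$ is smooth. \qed

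\section{The fiber Leray projector}\label{app:leray}

We prove Proposition \ref{prop:leray}. Let $g_k:=\frac1{2\pi}K_0(|k||X|)$ and $g_0:=-\frac1{2\pi}\log|X|$. Then $\PP_k-\PP_0$ is the convolution with the Hessian of $g_k-g_0$. The series of the Bessel function $K_0$ gives
\[
g_k-g_0=C(k)+\frac1{2\pi}\sum_{j\ge1}\frac{(k|X|/2)^{2j}}{(j!)^2}\Big(\sum_{l=1}^j\frac1l-\gamma_E-\log\frac{|X|}2-\log|k|\Big),
\]
where $\gamma_E$ is Euler's constant. The Hessian removes $C(k)$.

The third derivatives of each term are $O(1/|X|)$ on bounded sets. Each term therefore defines a compact operator $L^2\to H^1$, and the series converge in operator norm for all $k^2\in\C$. This proves the decomposition.

The kernel of $\cS^{\rm II}(0)$ is the constant $-\frac1{4\pi}I$. The symmetric extension of $\zeta$ has integral $2(\int_\Omega\zeta_1)e_1$, which gives the formula for $\cS^{\rm II}(0)$. The kernel of $\cS$ is real, symmetric and even, so $\cS$ is self-adjoint.

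Finally let $\int_\Omega\zeta_1=0$. By Plancherel's theorem and monotone convergence,
\[
\langle\cS\zeta,\zeta\rangle=\lim_{k\to0}\langle\cS_k\zeta,\zeta\rangle=\lim_{k\to0}\frac12\int_{\R^2}\frac{|\eta\cdot\hat\zeta|^2}{|\eta|^2(|\eta|^2+k^2)}\,d\eta=\|\chi\|_{L^2(\HH)}^2 .
\]
The limit is finite because $\hat\zeta(0)=0$. \qed

\section{Existence of pairs of Morse index one}\label{app:exist}

We prove Proposition \ref{prop:exist}. The variational principle is Norbury's \cite{No}; we include a proof because we need the maximizing property. With $F_0(t):=\int_\mu^tf_0$, we maximize
\[
\mathcal F(\varphi):=\int_\HH F_0(\varphi-cy)\qquad\text{over}\qquad \varphi\in\dot H^1_0(\HH),\quad\|\nabla\varphi\|_{L^2(\HH)}^2\le2E .
\]

\noindent{\sc Bounds.} Let $w:=(\varphi-cy)_+$. On almost every vertical line, $w$ vanishes at $y=0$ and for large $y$. Hence
\[
\int_\HH|\nabla w|^2+c^2|\{w>0\}|=\int_{\{w>0\}}|\nabla\varphi|^2\le2E .
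\]
So $w$ is bounded in $H^1(\HH)$ and in every $L^p(\HH)$, $p<\infty$, and $\sup\mathcal F$ is finite. The supremum is positive, because the Dirichlet norm does not control pointwise values.

\smallskip
\noindent{\sc Compactness.} By Steiner symmetrization in $x$, we may choose a maximizing sequence which is nonnegative, even in $x$ and nonincreasing in $|x|$. If $w(x,y)>\mu$, then for $|x'|\le|x|$,
\[
\int_0^y\varphi_y(x',y')^2\,dy'\ge\frac{(cy+\mu)^2}{y}\ge\max\{4c\mu,\,c^2y\}.
\]
Integrating in $x'$ gives $|x|\le E/\max\{4c\mu,c^2y\}$.

In particular the part of $\{w>\mu\}$ above height $R$ lies in a vertical strip of width $O(1/R)$. On this strip $\int w^2=O(1/R)$, since $\sup_x\int w^2dy\le\|w\|_{H^1(\HH)}^2$. By interpolation with the $L^p$ bounds, the tails of $\mathcal F$ are uniformly small. By Rellich's theorem a weak limit $\varphi$ is a maximizer, with the same symmetry and monotonicity.

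\smallskip
\noindent{\sc The equation.} Since $f_0(\varphi-cy)\not\equiv0$, the constraint is saturated and $-\Delta\varphi=\ell f_0(\varphi-cy)$ for some constant $\ell$. Testing with $\varphi$ shows that $\ell>0$.

Extended by zero, $w\in H^1(\R^2)$ satisfies $-\Delta w\le\ell f_0(w)\in L^2(\R^2)$. The local maximum estimate for subsolutions gives $w\to0$ at infinity. As $\mu>0$, the vorticity $\omega:=\ell f_0(\varphi-cy)$ is continuous with compact support in $\HH$. It is therefore a vortex pair.

\smallskip
\noindent{\sc The index.} Let $h\in C_c^\infty(\HH)+\R\varphi$ satisfy $\int\nabla h\cdot\nabla\varphi=0$ and $\int|\nabla h|^2=2E$. The curve $\varphi\cos t+h\sin t$ satisfies the constraint, so
\[
0\ge\ell\,\frac{d^2}{dt^2}\Big|_{t=0}\mathcal F(\varphi\cos t+h\sin t)=\int f'h^2-\int\omega\varphi=-\mathfrak a(h).
\]
By density, $\mathfrak a\ge0$ on a hyperplane of $\dot H^1_0(\HH)$. The index is thus at most one, and it equals one by \eqref{aQ} and \eqref{positive}. \qed

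\end{document}
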